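# Flat moduli descriptions of ramified unitary local models in every signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smithling proved that the spin local models of ramified unitary groups are topologically flat. We give a scheme-theoretic moduli description of the flat local model for every signature, every parahoric level and every odd prime $p$. It consists of one linear condition: the Plücker vector of the Hodge filtration is primitive of type $(r,s)$. We deduce Pappas's conjecture on the wedge local model for all odd $p$. We also show that Smithling's strengthened spin conjecture is false, so that the spin conditions do have to be changed.

## 1. Introduction

### 1.1. The moduli problems

Let $F/F_0$ be a ramified quadratic extension of $p$-adic fields, $p$ odd, with uniformizers $\pi^2=\pi_0$. Fix $n=r+s\ge3$ with $0\le s\le r$. Put $m=\lfloor n/2\rfloor$ and $a^*=n+1-a$. Give $F^n$ the hermitian form $\phi(e_a,e_b)=\delta_{ab^*}$, with associated alternating and symmetric forms
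$$\langle x,y\rangle=\tfrac12\operatorname{Tr}(\pi^{-1}\phi(x,y)),\qquad (x,y)=\tfrac12\operatorname{Tr}\phi(x,y).$$
For $0\le j<n$ let $\Lambda_j$ be the $\mathcal O_F$-span of $\pi^{-1}e_1,\dots,\pi^{-1}e_j,e_{j+1},\dots,e_n$, and extend by $\Lambda_{j-n}=\pi\Lambda_j$. A *level* is a nonempty set $I\subset\{0,\dots,m\}$ such that, if $n$ is even, $m-1\in I$ implies $m\in I$. Levels index the conjugacy classes of parahoric subgroups.

Write $\Pi=\pi\otimes1$. The naive local model $\mathbb M_I^{\rm naive}$ classifies families of $\Pi$-stable rank $n$ direct summands $\mathcal F_j\subset\Lambda_j\otimes_{\mathcal O_{F_0}}R$, for $j\in\pm I+n\mathbb Z$. They must be compatible with the transition and periodicity maps, and satisfy
$$\mathcal F_{-j}=\mathcal F_j^\perp\ \text{ for }\langle\,,\rangle,\qquad \det(T-\Pi\mid\mathcal F_j)=(T-\pi)^s(T+\pi)^r.$$
The local model $\mathbb M_I^{\rm loc}$ is the closure of the generic fiber. The wedge model $\mathbb M_I^\wedge$ imposes, when $r\ne s$,
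$$\textstyle\bigwedge^{s+1}(\Pi+\pi\mid\mathcal F_j)=0,\qquad\bigwedge^{r+1}(\Pi-\pi\mid\mathcal F_j)=0 .$$

Let $V=F^n\otimes_{F_0}F=V_+\oplus V_-$, where $\Pi=\pm\pi$ on $V_\pm$. Put
$$\textstyle W=\bigwedge^nV,\qquad W^{r,s}=\bigwedge^rV_-\otimes\bigwedge^sV_+\subset W.$$
We have $W=W_1\oplus W_{-1}$, where $W_\varepsilon$ is spanned by the lines $\bigwedge^n\mathcal F$ for the $(\,,)$-Lagrangians $\mathcal F$ with $(-1)^{\dim\mathcal F/(\mathcal F\cap V_-)}=\varepsilon$. Put $W_\varepsilon^{r,s}=W^{r,s}\cap W_\varepsilon$.

For a subspace $U\subset W$, let $U(\Lambda_j)=U\cap\bigwedge^n(\Lambda_j\otimes_{\mathcal O_{F_0}}\mathcal O_F)$. This is a direct summand of the exterior power. We say that $\mathcal F_j$ *lies in* $U$ if
$$\textstyle\bigwedge^n\mathcal F_j\subset U(\Lambda_j)\otimes_{\mathcal O_F}R.$$
The spin model $\mathbb M_I^{\rm spin}\subset\mathbb M_I^\wedge$ of [PR2] requires all $\mathcal F_j$ to lie in $W_{(-1)^s}$. The strengthened spin model $\mathbb M_I^{\rm ss}\subset\mathbb M_I^{\rm spin}$ of [S3] requires them to lie in $W^{r,s}_{(-1)^s}$. All these schemes have the same generic fiber.

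We work over $\mathcal O_F$. When $r=s$, the conditions above, the new condition below, and our results all descend to $\mathcal O_{F_0}$.

### 1.2. Previous results

* Pappas and Rapoport conjectured that $\mathbb M_I^{\rm spin}=\mathbb M_I^{\rm loc}$. Smithling proved equality of the underlying topological spaces, in [S1] for odd $n$ and in [S2] for even $n$.
* In [S3] he showed that $\mathbb M_I^{\rm spin}$ need not be flat for odd $n$. He conjectured that $\mathbb M_I^{\rm ss}$ is always flat [S3, Conj. 1.3]. Luo [L1] proved this for $s=1$ and all $I$.
* Pappas [P] conjectured that $\mathbb M^\wedge_{\{0\}}$ is flat, and proved it for $s=1$. Luo [L2] proved it when $r>s$ and $p\ge2s-1$. A general proof was announced in [S3], and [L2] mentions an unpublished invariant-theoretic approach. I know of no written version of either.
* Lourenço, Richarz, Viehmann and Wedhorn [LRVW] give moduli descriptions of v-sheaf local models in great generality. For the corresponding schemes they obtain topological flatness and leave the scheme structure open.

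Thus for $s\ge2$ and arbitrary $n$, a flat moduli description was available only for $I=\{0\}$, $r>s$ and $p\ge 2s-1$.

### 1.3. New results

Let $P\subset W^{r,s}$ be the primitive part, that is, the kernel of the contraction $W^{r,s}\to\bigwedge^{n-2}V$ with $\langle\,,\rangle$. Define $\mathbb M_I^{\rm prim}\subset\mathbb M_I^{\rm naive}$ by the condition
$$\mathcal F_i\text{ lies in }P\quad\text{for all }i\in I.$$

**Theorem A.** *For every odd $p$, every signature and every level, $\mathbb M_I^{\rm prim}=\mathbb M_I^{\rm loc}$ as schemes. In particular $\mathbb M_I^{\rm prim}$ is flat.*

**Theorem B** (Pappas's conjecture). *For every odd $p$ and every signature, including $r=s$, the scheme $\mathbb M^\wedge_{\{0\}}$ is flat. If $r-s\le1$, then $\mathbb M^{\rm naive}_{\{0\}}$ is flat.*

**Theorem C.** *Suppose that $s\ge2$, $r-s\ge4$ and $\max I\ge4$. Then neither $\mathbb M_I^{\rm ss}$ nor $\mathbb M_I^{\rm spin}$ is flat.*

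Theorem C applies, for example, to signature $(n-2,2)$ at Iwahori level for every $n\ge8$. So the main theorem of [S2] cannot be upgraded to flatness for the same moduli problem, nor for the refinement in [S3]. Theorem A gives the upgrade for a corrected problem. We do not classify all the cases in which $\mathbb M_I^{\rm ss}$ is flat.

The main step is Theorem 5.1. It says that Plücker coordinates span all sections of the determinant line bundle on Schubert varieties of the ramified $SU_n$, in every odd characteristic.

Several ideas come from earlier work. The passage to affine flag varieties is due to Görtz [G] and Pappas–Rapoport. Section 3 adapts Ramanathan's argument with the diagonal [R]. The use of torus-fixed subschemes in Section 4 is inspired by Zhu [Z1] and by the boson–fermion correspondence. Related questions for $SL_n$ are studied in [KLMW].

## 2. Preliminaries

Let $k$ be an algebraic closure of the residue field of $F$.

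**Lemma 2.1.** *The space $P$ is spanned by the lines $\bigwedge^n\mathcal F$, for $\mathcal F$ in the generic fiber. Hence $P\subset W^{r,s}_{(-1)^s}$ and $\mathbb M_I^{\rm loc}\subset\mathbb M_I^{\rm prim}$.*

*Proof.* The spaces $V_\pm$ are dual Lagrangians for both forms. The generic fiber is the Grassmannian of subspaces $U\subset V_+$ of dimension $s$, with $\mathcal F=U\oplus(U^\perp\cap V_-)$. Its Plücker lines lie in $P$ and span a $GL(V_+)$-subrepresentation.

The contraction $W^{r,s}\to\bigwedge^{r-1}V_-\otimes\bigwedge^{s-1}V_+$ is surjective by the Lefschetz decomposition. By Pieri's rule its source has $s+1$ irreducible summands and its target has $s$. So $P$ is irreducible. ∎

**Lemma 2.2.** *Let $\mathbb M_I^{\rm loc}\subset\mathbb M'\subset\mathbb M_I^{\rm naive}$ be closed immersions. If $\mathbb M'_k=\mathbb M^{\rm loc}_{I,k}$, then $\mathbb M'=\mathbb M_I^{\rm loc}$.*

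*Proof.* Let $\mathcal I$ be the ideal of $\mathbb M_I^{\rm loc}$ in $\mathbb M'$. Flatness of $\mathbb M_I^{\rm loc}$ and the hypothesis give $\mathcal I/\pi\mathcal I=0$. Now use Nakayama's lemma and properness. ∎

### 2.1. Quoted results

Let $K=k((u))$, with conjugation $u\mapsto-u$. Define a hermitian form $h$ on $K^n$ and lattices $\lambda_j$ by the formulas used for $\phi$ and $\Lambda_j$. Write $\widehat L$ for the $h$-dual of a lattice $L$.

Let $LG$ be the loop group of $G=SU(h)$, and let $B$ be the Iwahori subgroup fixing all the $\lambda_j$. Parahoric subgroups $\mathcal P\subset LG$ will always contain $B$. A *Schubert variety* in $LG/\mathcal P$ is the reduced closure of a $B$-orbit. A *Schubert union* is a reduced finite union of Schubert varieties.

We use the following published results.

* **(Q1)** Schubert varieties are projective and normal. Every closed subscheme of finite type of $LG/\mathcal P$ is contained in one. The map $LG\to LG/\mathcal P$ has sections étale locally. [PR1, Thms. 0.2, 0.3, 1.4, and §9]
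* **(Q2)** For a reduced word $\underline w$ in the affine Weyl group, the Demazure variety $D(\underline w)$ is smooth and maps birationally onto the Schubert variety of $w$ in $LG/B$. It is Frobenius split compatibly with its boundary divisors. [PR1, §§8–9, especially Prop. 9.6 and its proof]
* **(Q3)** Let $(L_j)_{j\in\pm I+n\mathbb Z}$ be a chain of $R[[u]]$-lattices with $L_{j-n}=uL_j$, $\widehat L_j=L_{-j}$, and $L_{j'}/L_j$ projective of rank $j'-j$ over $R$. Then fpqc locally on $\operatorname{Spec}R$ it equals $(g\lambda_j)_j$ for a unitary $g$. The stabilizer of $(\lambda_j)_j$ in $LG$ is a parahoric subgroup. [PR1, §4]
* **(Q4)** The scheme $\mathbb M^{\rm loc}_{I,k}$ is reduced. [PR2, §4] together with [Z2]; see also [PZ].
* **(Q5)** $\mathbb M_I^{\rm spin}(k)=\mathbb M_I^{\rm loc}(k)$. [S1, S2]

We also use the basic properties of Frobenius splittings [BK, §§1.1–1.2]. Unions and intersections of compatibly split subschemes are compatibly split, hence reduced. Splittings descend along proper maps $f$ with $f_*\mathcal O=\mathcal O$, compatibly with images. On a split projective scheme, an ample line bundle has no higher cohomology, and its sections on a compatibly split subscheme extend.

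### 2.2. Lattice chains

Let $\mathcal N_I$ be the functor of chains as in (Q3) with $\det L_j=\det\lambda_j$. For even $n$, let $\tau$ be the unitary map interchanging $e_m$ and $e_{m+1}$.

The functor $\mathcal N_I$ is the orbit $LG\cdot\lambda_\bullet$, except when $n$ is even and $m\in I$. In that case it has the two components $LG\cdot\lambda_\bullet$ and $LG\cdot\tau\lambda_\bullet$, distinguished by the parity of $\dim L_m/(L_m\cap\lambda_m)$. Each component has the form $LG/\mathcal P$.

To see this, write $L_\bullet=g\lambda_\bullet$. Then $d=\det g$ is a unit of norm one in $R[[u]]$, so locally $d\equiv\pm1\bmod u$. If $d\equiv1$, then $d=x/\bar x$ with $x=(1+d)/2$. Multiplying $g$ on the right by $\operatorname{diag}(x^{-1},1,\dots,1,\bar x)$ then makes $d=1$. The other sign is reduced to this one using $-1$ for odd $n$ and $\tau$ for even $n$.

Identify $\Lambda_j\otimes k=\lambda_j/u^2\lambda_j$, with $\Pi$ corresponding to $u$. The rule
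$$\mathcal F_j=uL_j/u^2\lambda_j$$
defines a closed immersion $\mathbb M^{\rm naive}_{I,k}\hookrightarrow\mathcal N_I$. This is the embedding of [PR2, §3.3], scaled by $u^{-1}$. The determinant condition holds because $u$ has characteristic polynomial $T^n$ on $\lambda_j/uL_j$, so this module has Fitting ideal $(u^n)$.

The subscheme $\mathbb M^{\rm loc}_{I,k}$ is $B$-stable by loc. cit., reduced by (Q4), and connected by Zariski's connectedness theorem. It is therefore a Schubert union in one component of $\mathcal N_I$.

For $0\le i\le m$ let $J(i)$ be the smallest level containing $i$. Thus $J(i)=\{i\}$, except that $J(m-1)=\{m-1,m\}$ for even $n$. On each component of $\mathcal N_{J(i)}$ the map $L_\bullet\mapsto L_i$ is a monomorphism. In the exceptional case this holds because the stabilizer of $\lambda_{m-1}$ in $LG$ acts on the plane $\lambda_{m+1}/\lambda_{m-1}$ through $SO_2$. We regard points of such a component as single lattices $L=L_i$.

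### 2.3. Plücker and spinor embeddings

Let $b(x,y)$ be the coefficient of $u^{-2}$ in $h(x,y)$. This is a symmetric $k$-bilinear form with $b(ux,y)=-b(x,uy)$. For lattices in $K^n$, the symbol $\perp$ refers to $b$, so that $L^\perp=u^{-1}\widehat L$. For $L=L_i$ with $0\le i\le m$ we have
$$uL^\perp\subset L\subset L^\perp,\qquad\dim L^\perp/L=n-2i. \tag{1}$$
The $k$-points of $\mathcal N_{\{m\}}$ are exactly the lattices that are maximal isotropic for $b$.

For a bounded family of such lattices, take $A=u^{2N}\lambda_m$ contained in all of them, and put $Q=A^\perp/A$. This is a finite-dimensional nondegenerate quadratic space. We identify $L$ with the isotropic subspace $L/A$. Schubert varieties in $\mathcal N_{J(i)}$ thereby acquire Plücker embeddings in the projective space of lines $\mathbb P(\bigwedge^dQ)$, where $d=\dim L/A$. Put $\mathcal L=(\det L/A)^{-1}$.

Let $S$ be a simple module for the Clifford algebra of $Q$, with relations $xy+yx=b(x,y)$. We recall some standard facts; see [C] for the Clifford algebra statements.

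* For isotropic $L\subset Q$, the space $S^L=\{\sigma:L\sigma=0\}$ is a simple Clifford module for $L^\perp/L$. Its dimension is a power of $2$. If $l_1,\dots,l_d$ is a basis of $L$, then $l_1\cdots l_dS=S^L$.
* For maximal isotropic $M$, the space $S^M$ is a line $k\sigma_M$. This embeds the scheme $OG(Q)$ of maximal isotropic subspaces in $\mathbb P(S)$. We have $\mathcal O(-2)\cong\det M$, equivariantly for $\operatorname{Spin}(Q)$.
* We have $H^0(OG(Q),\mathcal O(1))=S^*$, since the spin weights are minuscule. If $\dim Q>0$ is even, the two components of $OG(Q)$ span the two half-spin summands of $S$.
* There is a nondegenerate bilinear form $\beta$ on $S$ with $\beta(x\sigma,\sigma')=\pm\beta(\sigma,x\sigma')$ for $x\in Q$.

Enlarging $N$ changes the Plücker and spinor embeddings only by linear inclusions of the ambient spaces. So $\mathcal L$, the bundle $\mathcal O(1)$ on $\mathcal N_{\{m\}}$, and the spaces of their sections given by linear forms do not depend on $N$. We enlarge $N$ without comment.

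## 3. Frobenius splitting of twisted products

Let $X\subset LG/\mathcal P$ be a Schubert variety, and let $Z\subset LG/\mathcal P'$ be a $\mathcal P$-stable Schubert variety. Put
$$X*Z=\{(g\mathcal P,gz):g\mathcal P\in X,\ z\in Z\}\subset LG/\mathcal P\times LG/\mathcal P'.$$
Étale locally on $X$ this is $X\times Z$, so it is a normal projective variety. For any Schubert variety $X'\subset LG/\mathcal P'$, we have $X\times X'\subset X*Z$ when $Z$ is large enough.

**Lemma 3.1.** *The variety $X*Z$ has a Frobenius splitting compatible with all its subvarieties of the form $X_0*Z_0$.*

*Proof.* Let $v,w$ be the minimal coset representatives indexing $X,Z$. We first find $x$ in the affine Weyl group with
$$\ell(vxw)=\ell(v)+\ell(x)+\ell(w).$$
Take a special vertex of the base alcove $\mathfrak a$ as origin. Choose a Weyl chamber $C$ with $v^{-1}\mathfrak a\subset-C$, and a finite Weyl element $x_0$ with $x_0w\mathfrak a\subset C$. Let $x=t_\nu x_0$, with $\nu$ deep in $C$. For each root $\alpha$ positive on $C$, the integer $\lfloor\alpha\rfloor$ weakly increases along the alcoves $v^{-1}\mathfrak a,\ \mathfrak a,\ x\mathfrak a,\ xw\mathfrak a$. So the lengths add.

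Choose reduced words for $v,x,w$. Then $D(\underline v\,\underline w)$ is an intersection of boundary divisors in $D(\underline v\,\underline x\,\underline w)$. By (Q2) it is split compatibly with the subvarieties attached to all subwords.

The natural map $D(\underline v\,\underline w)\to X*Z$ is birational with normal target, so the splitting descends. Each $X_0*Z_0$ is the image of the subvariety attached to a subword. ∎

When $\mathcal P=\mathcal P'$ and $Z$ is a point, $X*Z$ is the diagonal copy of $X$. So the Schubert unions in $X$ are simultaneously compatibly split, and their intersections are reduced.

**Proposition 3.2.** *Let $\mathcal A,\mathcal A'$ be line bundles on $LG/\mathcal P$, $LG/\mathcal P'$ that are ample on every Schubert variety.*

*(a) If $X*Z\subset X\times X'$, every section of $\mathcal A\boxtimes\mathcal A'$ on $X*Z$ extends to $X\times X'$.*

*(b) If $Y\subset X$ is a Schubert union with ideal $\mathcal I_Y$, then $\mathcal I_Y\otimes\mathcal A$ is globally generated on $X$.*

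*Proof.* (a) By Lemma 3.1 the section extends to some $X*Z^+$ containing $X\times X'$.

(b) Choose $c\ge1$ such that $\mathcal I_Y\otimes\mathcal A^{1+c}$ is globally generated, and let $f$ be one of its sections. Choose $Z\subset LG/\mathcal P$ with $X\times X\subset X*Z$. View $f$ as a section of $\mathcal A\boxtimes\mathcal A^c$ on the diagonal.

The diagonal meets the preimage $Y*Z$ of $Y$ in the diagonal copy of $Y$. So $f$ glues with the zero section on $Y*Z$. By Lemma 3.1 the glued section extends to $X*Z$.

Its restriction to $X\times X$ vanishes on $Y\times X$. It therefore equals $\sum f_l\otimes g_l$ with $f_l\in H^0(X,\mathcal I_Y\otimes\mathcal A)$. Hence $f=\sum f_lg_l$, which proves (b). ∎

## 4. Spinor coordinates

**Theorem 4.1.** *For every Schubert variety $X\subset\mathcal N_{\{m\}}$, the map $S^*\to H^0(X,\mathcal O(1))$ is surjective.*

We first treat certain finite schemes. Write $Q=\bigoplus_aQ_a$ according to the basis $e_1,\dots,e_n$, and let $p_a$ be the projectors. Each $Q_a$ is a cyclic $k[u]$-module, and the adjoint of $p_a$ is $p_{a^*}$.

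**Lemma 4.2.** *Let $\mathcal Z=\operatorname{Spec}R\subset OG(Q)$ be a finite closed subscheme whose universal subspace $M\subset Q_R$ is stable under $u$ and all $p_a$. Then $S^*\to H^0(\mathcal Z,\mathcal O(1))$ is surjective.*

*Proof.* Write $M=\bigoplus M_a$. Since $Q_a$ is cyclic, a $k$-point of $\mathcal Z$ is determined by the ranks of $M_1,\dots,M_m$.

Let $\mathbb G_m^m$ act by $t_a$ on $Q_a$ and by $t_a^{-1}$ on $Q_{a^*}$, for $a\le m$. It acts trivially on $\mathcal Z$, and by distinct characters on $\det M$ at distinct points. Its preimage in $\operatorname{Spin}(Q)$ is diagonalizable and acts on $\mathcal O(1)$ by distinct characters on distinct components of $\mathcal Z$. So we may assume that $R$ is local.

Choose a generator $\sigma_M$ of the spinor line, and put $E=\{\xi(\sigma_M):\xi\in S^*\}\subset R$. This subspace contains a unit. We show that it is an ideal.

Let $x$ be a formal variable, and put
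$$c_a(x)=\det(1+xu\mid M_a),\qquad g_a=(1+xu\,p_a)(1-xu\,p_{a^*})^{-1}\in SO(Q)(k[[x]]).$$
The module $M_{a^*}$ is dual to $Q_{a,R}/(M^\perp)_a$. The skew operator $u$ vanishes on $M^\perp/M$, which has rank at most one. It follows that $\det(1-xu\mid M_{a^*})=c_a(x)^{-1}$, and so $\det(g_a\mid M)=c_a(x)^2$.

Lift $g_a$ to $\tilde g_a\in\operatorname{Spin}(Q)(k[[x]])$ with $\tilde g_a\equiv1\bmod x$. It multiplies $\sigma_M$ by a square root of $c_a(x)^2$ with constant term $1$. Hence
$$\tilde g_a\sigma_M=c_a(x)\sigma_M.$$
The coefficients of $\tilde g_a$ are $k$-linear endomorphisms of $S$. Comparing coefficients shows that $E$ is stable under the subalgebra $R'\subset R$ generated by the coefficients of all the $c_a$.

It remains to see that $R'=R$. Let $f_a$ be the characteristic polynomial of $u$ on $Q_{a,R}/M_a$. Its reversal is $c_a(-x)^{-1}$, so $f_a\in R'[u]$. By cyclicity, $M_a=f_aQ_{a,R}$. The monic polynomial $f_a$ divides $u^{\dim Q_a}$ in $R[u]$, hence in $R'[u]$. So $M$ comes from a direct summand of $Q_{R'}$. Thus the closed immersion of $\mathcal Z$ into the Grassmannian factors through $\operatorname{Spec}R'$, which forces $R'=R$. ∎

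*Proof of Theorem 4.1.* We construct a cofinal family of Schubert varieties $X_N$. In each we find a scheme as in Lemma 4.2 of length $h^0(X_N,\mathcal O(1))$.

**Step 1: a deformation.** Fix $N\ge1$ and let $O=k[[z]]$. Choose $z_1,\dots,z_N\in zO$ such that $0,\pm z_1,\dots,\pm z_N$ are distinct. Put $\delta_j=\prod_{l\le j}(u^2-z_l^2)$.

Let $\Gamma$ and $\Gamma'$ be the free $O[u]$-modules on the standard bases of $\lambda_m$ and $\lambda_{n-m}=\lambda_m^\perp$. Put
$$\mathcal Q=\delta_N^{-1}\Gamma'/\delta_N\Gamma.$$
Define $b$ on $\mathcal Q$ as the coefficient of $u^{-2}$ in the expansion of $h$ at $u=\infty$. This is well defined because $h(\Gamma,\Gamma')\subset u^{-1}O[u]$. Modulo $z$ we recover $Q$. So $\mathcal Q$ is nondegenerate, and is isometric to $Q\otimes_kO$. The operator $u$ on $\mathcal Q$ is skew.

We construct smooth projective $O$-schemes $D_j$ for $0\le j\le N$. Each carries a $u$-stable maximal isotropic subbundle $M_j\subset\mathcal Q$ containing the image of $\delta_j\Gamma$. Start with $D_0=\operatorname{Spec}O$ and $M_0=\Gamma/\delta_N\Gamma$.

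Suppose $D_{j-1}$ is constructed, and write $M=M_{j-1}$. At a geometric point with field $\kappa$, the preimage of $M$ lies between $\delta_{j-1}\Gamma_\kappa$ and $\delta_{j-1}^{-1}\Gamma'_\kappa$. It is a free $\kappa[u]$-module of rank $n$. Hence
$$\mathcal E_j=\ker(u-z_j\mid\mathcal Q/M)$$
is a subbundle of rank $n$. Let $D_j=\mathbb P(\mathcal E_j)$.

For a geometric point $[v]$ of $D_j$, the vector $v\sigma_M$ is a nonzero pure spinor $\sigma_{M_j}$. If $v\in M^\perp$, then $M_j=M$. Otherwise we may choose the representative $v$ to be isotropic, and then
$$M_j=(M\cap v^\perp)+\kappa v. \tag{2}$$
Skewness of $u$ gives $(u+z_j)M\subset M\cap v^\perp$ and $(u-z_j)v\in M\cap v^\perp$. So $M_j$ is $u$-stable and contains the image of $\delta_j\Gamma$.

Since $D_j$ is reduced, $[v]\mapsto[v\sigma_M]$ defines a morphism $D_j\to OG(\mathcal Q)$ with the required properties. The pullback of $\mathcal O(1)$ is the previous pullback tensored with $\mathcal O_{\mathbb P(\mathcal E_j)}(1)$. Write $f:D=D_N\to OG(\mathcal Q)$ for the last of these morphisms.

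**Step 2: the generic fiber.** Here $v$ may be chosen in the generalized $z_j$-eigenspace of $u$, which is isotropic. Step (2) then changes only the generalized $\pm z_j$-eigenspaces. Consequently $\mathcal E_j$ is the constant bundle $(u-z_j)^{-1}\Gamma_\eta/\Gamma_\eta$, and
$$D_\eta=(\mathbb P^{n-1})^N,\qquad f^*\mathcal O(1)=\mathcal O(1,\dots,1).$$
Moreover $f_\eta$ is injective on points, because $M_N$ determines each $[v]$. The $n^N$ coordinate points give distinct subspaces $M_N$ that are stable under $u$ and all $p_a$.

**Step 3: the special fiber.** The reduced image $X_N$ of $D_k$ is irreducible and consists of maximal isotropic lattices. It is stable under the stabilizer of $\lambda_m$. So it is a Schubert variety in $\mathcal N_{\{m\}}$.

Every Schubert variety of $\mathcal N_{\{m\}}$ lies in some $X_N$. Indeed, given maximal isotropic lattices $M\ne M'$, choose $v\in M'\smallsetminus M$ with $uv\in M$. Then (2) replaces $M$ by a lattice having larger intersection with $M'$. So any such lattice can be reached from any other in finitely many steps.

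The map $D_k\to X_N$ is birational. Consider the open set where $u^{N-1}M_N\not\subset M_0$ and $u^{N-1}M_0\not\subset M_N$. It contains the point with $M_j=\operatorname{diag}(u^{-j},1,\dots,1,u^j)\lambda_m$.

Consecutive $M_j$ meet in codimension at most one. So $uM_j\subset M_{j\pm1}$, and $H=\bigcap_jM_j$ has codimension at most $N$ in each $M_j$. On the open set, it follows that $H=M_0\cap M_N$ and that $M_0/H$ and $M_N/H$ are cyclic of length $N$. Counting dimensions gives
$$M_j=H+u^{N-j}M_N+u^jM_0.$$
This holds for points over any field, so it gives a rational inverse. Since $X_N$ is normal, $f_{k*}\mathcal O_{D_k}=\mathcal O_{X_N}$.

**Step 4: counting.** The sheaf $f_*\mathcal O_D$ is $O$-flat, and $(f_*\mathcal O_D)/z$ injects into $f_{k*}\mathcal O_{D_k}=\mathcal O_{X_N}$. The structure sheaf of $OG(\mathcal Q)$ surjects onto $\mathcal O_{X_N}$, so this injection is an isomorphism. By Nakayama's lemma, $f_*\mathcal O_D=\mathcal O_{\mathcal X}$ for an $O$-flat closed subscheme $\mathcal X\subset OG(\mathcal Q)$ with $\mathcal X_k=X_N$.

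Frobenius splitting gives $H^1(X_N,\mathcal O(1))=0$. Therefore
$$h^0(X_N,\mathcal O(1))=h^0(\mathcal X_\eta,\mathcal O(1))=h^0(D_\eta,f^*\mathcal O(1))=n^N.$$
Let $\mathcal Z\subset X_N$ be the special fiber of the flat closure in $\mathcal X$ of the $n^N$ points of Step 2. It has length $n^N$. It satisfies the hypothesis of Lemma 4.2, which is a closed condition. So the composite
$$S^*\to H^0(X_N,\mathcal O(1))\to H^0(\mathcal Z,\mathcal O(1))$$
is surjective. The last two spaces both have dimension $n^N$, so the first map is surjective.

Finally, sections on any Schubert variety $X\subset X_N$ extend to $X_N$. ∎

## 5. Plücker coordinates

Fix $0\le i\le m$ and a component $\mathrm{Fl}=LG/\mathcal P$ of $\mathcal N_{J(i)}$.

**Theorem 5.1.** *For every Schubert variety $X\subset\mathrm{Fl}$, the map $(\bigwedge^dQ)^*\to H^0(X,\mathcal L)$ is surjective.*

*Proof.* **Step 1: $\mathcal L$ is a direct summand of a square of spinor bundles.** The spaces $S^L$, for $L\in X$, form a subbundle $\mathcal S\subset S\otimes\mathcal O_X$.

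Chevalley's linear identification of $\bigwedge Q$ with the Clifford algebra sends a wedge of mutually orthogonal vectors to their product. Together with $\beta$, it gives a linear map
$$\textstyle\gamma:\bigwedge^dQ\to\operatorname{End}(S)\cong S\otimes S.$$
For a basis $l_1,\dots,l_d$ of $L$, the operator $l_1\cdots l_d$ has image $S^L$ and is self-adjoint up to sign. So $\gamma(l_1\wedge\dots\wedge l_d)$ is a nondegenerate tensor in $S^L\otimes S^L$.

Thus $\gamma$ restricts to an everywhere nondegenerate map $\mathcal L^{-1}\to\mathcal S\otimes\mathcal S$. Taking the inverse tensor, and dualizing $\gamma$, gives maps
$$\mathcal L\xrightarrow{\ \iota\ }\mathcal S^*\otimes\mathcal S^*\xrightarrow{\ \gamma^*\ }\mathcal L .$$
Their composite is multiplication by $\operatorname{rank}\mathcal S$. This is a power of $2$, hence invertible in $k$.

Let $f\in H^0(X,\mathcal L)$. It suffices to show that $\iota(f)$ comes from some $\xi\in S^*\otimes S^*$. The linear form $\xi\circ\gamma$ then restricts to $(\operatorname{rank}\mathcal S)f$.

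**Step 2: passage to pairs of maximal isotropic lattices.** Let $\widetilde X\to X$ classify triples $(L,M_1,M_2)$ with $M_1,M_2\supset L$ maximal isotropic. It is smooth over $X$, hence reduced. By §2.3 applied to $L^\perp/L$,
$$H^0(X,\mathcal S^*\otimes\mathcal S^*)=H^0(\widetilde X,\mathcal O(1,1)).$$
By (1), $M_1$ and $M_2$ are lattices, hence points of $\mathcal N_{\{m\}}$.

Fix components $LG/\mathcal P_1$ and $LG/\mathcal P_2$ of $\mathcal N_{\{m\}}$ such that the corresponding part $\widetilde X'$ of $\widetilde X$ is nonempty. Different components lie in different half-spin summands of $S$. So it suffices to find $\xi$ on each $\widetilde X'$ separately.

The incident pairs $L\subset M_1$ in the chosen components form a component of $\mathcal N_{\{i,m\}}$, so $LG$ is transitive on them. The same holds for $M_2$. Therefore, when $M_1$ is the base point, the pairs $(L,M_2)$ with $L\subset M_1\cap M_2$ form the $\mathcal P_1$-stable Schubert variety
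$$\widetilde Z=\mathcal P_1\mathcal P/(\mathcal P\cap\mathcal P_2)\subset LG/(\mathcal P\cap\mathcal P_2).$$
Let $Z$ be its image in $LG/\mathcal P_2$. On open cells, $\widetilde Z\to Z$ is a projection of affine spaces. Since $Z$ is normal, the direct image of $\mathcal O_{\widetilde Z}$ is $\mathcal O_Z$.

Choose a Schubert variety $X_1\subset LG/\mathcal P_1$ containing every $M_1$ that occurs in $\widetilde X'$. Then $\widetilde X'\subset X_1*\widetilde Z$. The map
$$q:X_1*\widetilde Z\to X_1*Z$$
that forgets $L$ satisfies $q_*\mathcal O=\mathcal O$, as one checks étale locally on $X_1$.

**Step 3: extension.** Extend $f$ to a Schubert variety containing $X$ and every $L$ that occurs in $X_1*\widetilde Z$. Applying $\iota$ extends $\iota(f)|_{\widetilde X'}$ to a section of $\mathcal O(1,1)$ on $X_1*\widetilde Z$.

This section descends along $q$ to $X_1*Z$. By Proposition 3.2(a) it extends to a product $X_1\times X_2$ of Schubert varieties. By the Künneth formula and Theorem 4.1, it comes from $S^*\otimes S^*$. ∎

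**Corollary 5.2.** *Let $Y\subset\mathrm{Fl}$ be a Schubert union, with linear span $\langle Y\rangle\subset\bigwedge^dQ$. Then $\dim\langle Y\rangle=h^0(Y,\mathcal L)$. Every closed subscheme $Y'\subset\mathrm{Fl}$ of finite type that is contained in $\mathbb P\langle Y\rangle$ is contained in $Y$.*

*Proof.* By (Q1), some Schubert variety $X$ contains $Y$ and $Y'$. Sections of $\mathcal L$ on $Y$ extend to $X$, so they are linear forms by Theorem 5.1. This proves the first claim.

By Proposition 3.2(b) and Theorem 5.1, the ideal of $Y$ in $X$ is generated by linear forms. That is, $Y=X\cap\mathbb P\langle Y\rangle$ as schemes. ∎

## 6. Proof of Theorem A

By Lemmas 2.1 and 2.2, it suffices to prove that $\mathbb M^{\rm prim}_{I,k}\subset\mathbb M^{\rm loc}_{I,k}$.

**The component.** Both schemes lie in the same component $\mathrm{Fl}_I$ of $\mathcal N_I$. This needs proof only when $n$ is even and $m\in I$. In that case $(\,,)$ is perfect on $\Lambda_m$, and $\mathcal F_m$ is Lagrangian for it. We have $W(\Lambda_m)=W_1(\Lambda_m)\oplus W_{-1}(\Lambda_m)$, and the two summands distinguish the two families of Lagrangians, also over $k$. Since $P\subset W_{(-1)^s}$, the condition at $m$ determines the family, and hence the component.

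**One lattice.** Fix $i\in I$. Put $Y_i=\mathbb M^{\rm loc}_{J(i),k}$, and let $\mathrm{Fl}_i$ be the component of $\mathcal N_{J(i)}$ containing it. On $\mathbb M^{\rm naive}_{J(i),k}$, the Plücker map of $L_i$ is that of $\mathcal F_i$ followed by a linear inclusion
$$\textstyle\bigwedge^n(\Lambda_i\otimes k)\cong\bigwedge^n(u^{-1}\lambda_i/u\lambda_i)\hookrightarrow\bigwedge^dQ.$$
By Lemma 2.1, $\langle Y_i\rangle\subset P(\Lambda_i)\otimes k$. On the other hand,
$$\dim\langle Y_i\rangle=h^0\big(Y_i,(\det\mathcal F_i)^{-1}\big)\ \ge\ h^0\big(\mathbb M^{\rm loc}_{J(i),F},(\det\mathcal F_i)^{-1}\big)\ \ge\ \dim P.$$
The equality is Corollary 5.2. The first inequality is semicontinuity on the flat scheme $\mathbb M^{\rm loc}_{J(i)}$. The second holds because the generic fiber spans $P$. Hence
$$\langle Y_i\rangle=P(\Lambda_i)\otimes k.$$
By Corollary 5.2, the subscheme of $\mathbb M^{\rm naive}_{J(i),k}\cap\mathrm{Fl}_i$ on which $\mathcal F_i$ lies in $P$ is exactly $Y_i$.

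**The chain.** Let $\rho_i:\mathrm{Fl}_I\to\mathrm{Fl}_i$ be the projections. We have shown that
$$\mathbb M^{\rm prim}_{I,k}\subset Y:=\bigcap_{i\in I}\rho_i^{-1}(Y_i).$$
Each $\rho_i$ is smooth and proper, so $\rho_i^{-1}(Y_i)$ is a Schubert union. Hence $Y$ is reduced.

A $k$-point of $Y$ is a self-dual periodic chain whose $J(i)$-subchain lies in $\mathbb M^{\rm spin}_{J(i)}(k)$ for each $i\in I$. For such chains, the remaining conditions defining $\mathbb M_I^{\rm spin}$ involve one lattice at a time. So the point lies in $\mathbb M_I^{\rm spin}(k)$, which equals $\mathbb M_I^{\rm loc}(k)$ by (Q5). As $Y$ is reduced, $Y\subset\mathbb M^{\rm loc}_{I,k}$. ∎

## 7. Proof of Theorem B

We show that points of $\mathbb M^\wedge_{\{0\},k}$, with values in any $k$-algebra, lie in $P$. Theorem A and Lemma 2.2 then give flatness. We use the following classical fact.

**(∗)** Let $\mathbb G_a$ act on $kx\oplus ky$ by $x\mapsto x+ty$, $y\mapsto y$. The space of invariants in $(kx\oplus ky)^{\otimes d}$ is graded by the degree $j$ in $x$. Its degree $j$ part has dimension $\binom dj-\binom d{j-1}$ if $j\le d/2$, and is zero otherwise.

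Indeed, tensor powers of the standard $SL_2$-module have good filtrations. So these dimensions are the same as in characteristic zero [J, II.2.13, II.4.16, II.4.21].

**The primitive lattice.** After unramified base change, $\Lambda_0$ has a $\phi$-orthonormal basis $f_1,\dots,f_n$. Then $\Lambda_0\otimes\mathcal O_F$ is the orthogonal sum of symplectic planes $H_a$ with bases $f_a,\Pi f_a$. Put $\omega_a=f_a\wedge\Pi f_a$. We have
$$W(\Lambda_0)=\bigoplus_\Sigma H_\Sigma\otimes C_\Sigma,\qquad H_\Sigma=\bigotimes_{a\in\Sigma}H_a .$$
Here $\Sigma\subset\{1,\dots,n\}$ runs over subsets of size $d=n-2c$, with $c\ge0$. The module $C_\Sigma$ is spanned by the products of $c$ distinct $\omega_a$ with $a\notin\Sigma$.

The space $W^{r,s}$ is the $(s-r)\pi$-eigenspace of the derivation induced by $\Pi$. This derivation acts only on the factor $H_\Sigma$. Contraction acts only on the factor $C_\Sigma$. Therefore
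$$P(\Lambda_0)=\bigoplus_\Sigma H_\Sigma^0\otimes C_\Sigma^0,$$
where $H_\Sigma^0$ is the eigenlattice and $C_\Sigma^0$ is the kernel of contraction. They are direct summands, of ranks $\binom d{s-c}$ and $\binom{2c}c-\binom{2c}{c-1}$ respectively. We now identify their reductions.

(a) *$H_\Sigma^0\otimes k$ is the space of tensors that are fixed by $(1+t\Pi)^{\otimes d}$ and have degree at most $s-c$ in the $f_a$.*

Both spaces vanish if $c>s$, so assume $c\le s$. The eigenspace is spanned by tensors with $s-c$ factors $(\Pi+\pi)f_a$ and all other factors $(\Pi-\pi)f_a$. Expanding in the integral bases $f_a,(\Pi-\pi)f_a$ gives the degree bound. The operator $(1+t\Pi)^{\otimes d}$ acts on the eigenspace by a scalar congruent to $1$ modulo $\pi$. This proves one inclusion. Since $s-c\le d/2$, the dimensions agree by (∗).

(b) *$C_\Sigma^0\otimes k$ is the subspace of $C_\Sigma\otimes k$ fixed by multiplication by $\prod_{a\notin\Sigma}(1+t\omega_a)$.*

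In characteristic zero, primitive elements of middle degree are killed by multiplication by $\sum\omega_a$. So they are fixed by its exponential. This gives one inclusion. The dimensions agree by (∗), applied with $x=1$ and $y=\omega_a$.

**The Plücker vector.** Let $R$ be a $k$-algebra, let $\mathcal F\in\mathbb M^\wedge_{\{0\}}(R)$, and let $w$ be a local generator of $\bigwedge^n\mathcal F$. It has three properties.

1. It is fixed by $\bigwedge^n(1+t\Pi)$, because $\det(1+t\Pi\mid\mathcal F)=1$.
2. It has degree at most $s$ in the $f_a$. For $r>s$, the wedge condition says that the $(s+1)$-minors of $\mathcal F\to\Lambda_{0,R}/\Pi\Lambda_{0,R}$ vanish, and the claim follows by Laplace expansion. For $r-s\le1$ it already follows from property 1 and (∗), which bound the degree by $n/2$.
3. It is fixed by multiplication by $\prod_a(1+t\omega_a)$. This closed condition holds on the generic fiber of the Lagrangian Grassmannian of $\Lambda_0$. That scheme is flat, so the condition holds everywhere on it.

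All three properties respect the decomposition by $\Sigma$. By (a), the $\Sigma$-component of $w$ lies in $H_\Sigma^0\otimes C_\Sigma\otimes R$. By (b), it lies in $H_\Sigma\otimes C_\Sigma^0\otimes R$. The intersection of these is $H_\Sigma^0\otimes C_\Sigma^0\otimes R$. So $\mathcal F$ lies in $P$.

For $r-s\le1$ the wedge condition was not needed, which proves the second assertion. ∎

Restricting to the standard chart around $\mathcal F=\Pi\Lambda_0$ gives the following.

**Corollary 7.1.** *In every odd characteristic, for $n\ge3$ and $s\le n/2$, the scheme of symmetric $n\times n$ matrices defined by $X^2=0$, $\bigwedge^{s+1}X=0$ and $\det(T-X)=T^n$ is reduced.*

## 8. Proof of Theorem C

The counterexample rests on a simple fact. The $4\times4$ Pfaffians of a generic skew matrix lie in the radical of the ideal of $3\times3$ minors, but not in that ideal.

### 8.1. A block of dimension four

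Take $n=4$. Let $\nu$ be the $K$-linear map with $e_1\mapsto e_3$, $e_2\mapsto-e_4$ and $e_3,e_4\mapsto0$. It is skew for $h$ and has square zero, so $1+x\nu\in G$. Over $k[x]/(x^2)$, put $L_j=(1+x\nu)\lambda_j$ and $\mathcal F_j=uL_j/u^2\lambda_j$ for all $j\in\mathbb Z$.

**Lemma 8.1.**

*(a) $(\mathcal F_j)$ is a point of the Iwahori local model of signature $(2,2)$. In particular every $\mathcal F_j$ lies in $W_1^{2,2}$.*

*(b) If $4\mid j$, then $\mathcal F_j$ lies in $W_1^{4,0}$.*

*(c) There is a sign $\eta$ such that $\mathcal F_j$ lies in $W_\eta^{3,1}$ whenever $4\nmid j$.*

*Proof.* (a) The subspace $Fe_1+Fe_2$ defines a point of the generic fiber. It specializes to $\operatorname{diag}(u^{-1},u^{-1},-u,-u)\lambda_\bullet$. This diagonal matrix represents an element of infinite order in the affine Weyl group, so its reduced words involve every simple reflection. Hence the local model contains every Schubert curve in $LG/B$.

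The base alcove has vertices $\lambda_0,\lambda_2,\tau\lambda_2$, and $1+x\nu$ fixes $\lambda_0$ and $\tau\lambda_2$. So our point lies on a Schubert curve.

(b) Here $\mathcal F_j=\Pi\Lambda_j$, which is the reduction of $V_-$.

(c) Write the standard basis of $\Lambda_j$ as $\epsilon_a=\pi^{-d_a}e_a$. For a vector $v$ put $v^\pm=(\Pi\pm\pi)v\in V_\pm$. The element
$$\omega=\sum_ae_{a^*}^+\wedge e_a^-=\sum_a\kappa_a\,\epsilon_{a^*}^+\wedge\epsilon_a^-,\qquad\kappa_a=(-1)^{d_a}\pi^{d_a+d_{a^*}},$$
is $GL(V_+)$-invariant. So $\Omega=\omega\wedge\bigwedge^2V_-\subset W^{3,1}$ is an irreducible representation of $GL(V_+)$. It has multiplicity one in $W$: the center separates the spaces $W^{r,s}$, and $W^{3,1}$ has summands of dimensions $6$ and $10$. Since $GL(V_+)$ preserves $W_{\pm1}$, we get $\Omega\subset W_\eta^{3,1}$ for a sign $\eta$ independent of $j$.

Let $w=\epsilon_1^-\wedge\dots\wedge\epsilon_4^-$. Let $w_{ab}$ be obtained from $w$ by replacing $\epsilon_b^-$ with $\epsilon_a$. For $4\nmid j$ we have $\kappa_4=-\kappa_1$. Using $\epsilon_a^+=\epsilon_a^-+2\pi\epsilon_a$, we find
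$$\omega\wedge\epsilon_2^-\wedge\epsilon_3^-=-2\kappa_1(w+\pi w_{11}+\pi w_{44}),\qquad
\omega\wedge\epsilon_3^-\wedge\epsilon_4^-=2\pi(\kappa_2w_{31}-\kappa_1w_{42}).$$
The module $\mathcal F_j$ has basis
$$\Pi\epsilon_1+x\Pi^{1-d_1+d_3}\epsilon_3,\quad\Pi\epsilon_2-x\Pi^{1-d_2+d_4}\epsilon_4,\quad\Pi\epsilon_3,\quad\Pi\epsilon_4 .$$
Its Plücker vector is $w+xw'$, with $w'$ as in the table.

| $j\bmod4$ | $w'$ | $\kappa_1/\kappa_2$ |
|---|---|---|
| $1$ | $w_{31}$ | $-\pi$ |
| $2$ | $w_{31}-w_{42}$ | $1$ |
| $3$ | $-w_{42}$ | $\pi^{-1}$ |

In each case the two displayed identities show that $w$ and $w'$ belong to $\Omega(\Lambda_j)\otimes k$. ∎

### 8.2. A point of the strengthened spin model

Assume the hypotheses of Theorem C, so that $s+2\le m$. Split the basis into three orthogonal blocks:
$$\{e_1,e_2,e_{2^*},e_{1^*}\},\qquad\{e_3,e_4,e_{4^*},e_{3^*}\},\qquad\text{the remaining vectors}.$$
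Each $\Lambda_j$ is a direct sum of standard lattices in these blocks.

Let $\nu_1,\nu_2$ be copies of $\nu$ on the first two blocks. Let $g_0$ be the unitary map with $e_a\mapsto u^{-1}e_a$ and $e_{a^*}\mapsto-ue_{a^*}$ for $5\le a\le s+2$, fixing the other basis vectors. Over $R=k[x,y]/(x^2,y^2)$ put
$$g=(1+x\nu_1)(1+y\nu_2)g_0,\qquad L_j=g\lambda_j,\qquad\mathcal F_j=uL_j/u^2\lambda_j=\mathcal F_j^1\oplus\mathcal F_j^2\oplus\mathcal F_j^3 .$$

The family $\mathcal F_j^3$ is the reduction of a generic point of signature $(r-6,s-2)$ for the third block. That point is spanned by $e_a^\pm$ for $5\le a\le s+2$, and by $e_a^-$ for $s+2<a<(s+2)^*$. Together with Lemma 8.1(a), this shows that $(\mathcal F_j)\in\mathbb M_I^{\rm naive}(R)$.

The matrix of $\Pi$ is divisible by $x$ on $\mathcal F_j^1$ and by $y$ on $\mathcal F_j^2$. It is constant of rank $s-2$ on $\mathcal F_j^3$. Since $x^2=y^2=0$, we get $\bigwedge^{s+1}(\Pi\mid\mathcal F_j)=0$. So the wedge condition holds.

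Under wedge products for orthogonal sums, the types $(r,s)$ add and the signs $\varepsilon$ multiply. It follows that $\mathcal F_j^1\oplus\mathcal F_j^2$ lies in $W_1^{6,2}$:

* If one of the two block lattices has index divisible by $4$, use Lemma 8.1(b) for it and (a) for the other.
* Otherwise use Lemma 8.1(c) for both, and $\eta^2=1$.

Hence $\mathcal F_j$ lies in $W^{r,s}_{(-1)^s}$ for every $j$. Thus $(\mathcal F_j)\in\mathbb M_I^{\rm ss}(R)$.

### 8.3. The point is not in the local model

Fix $i\in I$ with $i\ge4$. Let $\widetilde Y\to\mathbb M^{\rm loc}_{I,k}$ classify maximal isotropic subspaces $M\supset L_i$ of $Q$. This map is smooth, so $\widetilde Y$ is reduced by (Q4).

At a $k$-point of $\widetilde Y$,
$$\dim\lambda_i/(\lambda_i\cap M)\le\dim\lambda_i/(\lambda_i\cap L_i)=\operatorname{rank}(\Pi\mid\mathcal F_i)\le s .$$
So any $s+2$ vectors of $\lambda_i$ have a nontrivial linear combination in $M$. They also anticommute in the Clifford algebra, because $\lambda_i$ is isotropic. Therefore
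$$v_1\cdots v_{s+2}\,\sigma_M=0\qquad\text{for all }v_1,\dots,v_{s+2}\in\lambda_i. \tag{3}$$
Since $\widetilde Y$ is reduced, (3) holds at all its $R$-points.

If our point were in $\mathbb M_I^{\rm loc}(R)$, then (3) would hold for $M=g\lambda_m$. Take
$$v_a=u^{-1}e_a\quad(1\le a\le4),\qquad v_a=e_{a^*}\quad(5\le a\le s+2).$$
These lie in $\lambda_i$ because $i\ge4$. For $a\le4$ put $v_a'=-u^{-1}e_{a^*}$, so that $b(v_a,v_c')=\delta_{ac}$.

Let $\sigma_0$ be a pure spinor of $g_0\lambda_m$. The subspace $M$ is obtained from $g_0\lambda_m$ by replacing the basis vectors $v_1,v_2,v_3,v_4$ with
$$v_1-xv_2',\qquad v_2+xv_1',\qquad v_3-yv_4',\qquad v_4+yv_3'.$$
Hence $\sigma_M=(1+xv_1'v_2')(1+yv_3'v_4')\sigma_0$, and
$$v_1\cdots v_{s+2}\,\sigma_M=\pm\,xy\,v_5\cdots v_{s+2}\,\sigma_0 .$$
This is nonzero, because $v_5,\dots,v_{s+2}$ are dual to the vectors $u^{-2}e_5,\dots,u^{-2}e_{s+2}$ of $g_0\lambda_m$. This contradicts (3).

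So $\mathbb M_I^{\rm ss}$, and a fortiori $\mathbb M_I^{\rm spin}$, is strictly larger than the closure of its generic fiber. Neither is flat. ∎
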